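\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\st}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\MS}{SS}

\begin{document}
\title[Legendrian mean curvature flow through singularities]{Legendrian mean curvature flow through singularities in $\mathbb{R}^{5}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the mean curvature flow of Legendrian surfaces in $\R^5$ that carry a microlocal sheaf. We prove that this flow has exactly one weak continuation through its singularities, with no assumption on their nature. The continuation depends continuously on the initial datum and vanishes in finite time.
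\end{abstract}

\maketitle

\section{Introduction}

Our aim is the following well-posedness result.

\begin{theorem}\label{main}
Let $n\le2$, let $X$ be an admissible sheaf on $\R^n\times\R$, and let $T>0$. Then Legendrian mean curvature flow in $\R^{2n+1}$ has a weak solution $F$ on $[0,T]$ with $F_0=X$, and it is unique up to a unique isomorphism extending the identity of $X$. In addition:
\begin{enumerate}
\item[(i.)] Every morphism between initial data extends uniquely to the solutions. The interleaving distance between two solutions is non-increasing in time.
\item[(ii.)] The solution agrees with every flow starting from $X$ that is classical outside a closed set whose time slices almost all have zero $n$-dimensional measure.
\item[(iii.)] The projection to $\C^n$ of the Legendrian of $F_t$ stays in the convex hull of its initial position.
\end{enumerate}
\end{theorem}

The definitions are in Sections \ref{secdef} and \ref{secclassical}. Roughly, an admissible sheaf is a compact Legendrian, which may be very singular, together with the data that make its Floer theory unobstructed. A weak solution is a family for which the areas cut off by Lagrangian planes obey the same differential inequalities as they do along a smooth flow.

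Joyce \cite{J}, refining a proposal of Thomas and Yau \cite{TY}, conjectured that a graded Lagrangian with unobstructed Floer cohomology has a unique mean curvature flow with surgeries, defined for all time. Theorem \ref{main} proves a weak form of the existence and uniqueness in this conjecture for compact exact Lagrangians in $\C^2$, with sheaves in place of bounding cochains. In $\C^2$ the predicted limit is empty, and we confirm this in Section \ref{secext}. Rutherford and Sullivan \cite{RS} attach a sheaf to each augmentation of a Legendrian surface (see \cite{NRSSZ} for knots), so we have the following consequence.

\begin{corollary}\label{maincor}
Let $\Lambda\subset\R^5$ be a closed connected embedded Legendrian surface with zero Maslov class. Choose a compactly supported sheaf of microlocal rank one on $\Lambda$, for instance one given by a $\Z$-graded augmentation to $\Z/2$. Then the Legendrian mean curvature flow of $\Lambda$ has a unique weak continuation beyond the first time at which it ceases to be smooth and embedded.
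\end{corollary}

The Legendrian flow was introduced by Smoczyk \cite{S}. For $n=1$ it lifts the curve shortening flow, which Angenent \cite{A} continued through singularities. Drugan, He and Warren \cite{DHW} studied this case and proved that certain balanced figure-eights shrink to a point. Grayson \cite{G} had conjectured that they all do, and this was recently proved by Angenent, Sesum and Sun \cite{ASS}. These results rest on counting zeros of solutions to parabolic equations, a tool that is not available for surfaces.

For Lagrangian surfaces, Neves \cite{N} showed that singularities cannot be avoided. The flow has been restarted at transverse double points \cite{BM}, continued through certain neck pinches \cite{LSS} (see also \cite{Sz}), and continued under circle symmetry \cite{LO}. Entire graphs have a unique viscosity solution \cite{CP}. The general weak flows of \cite{Bk} and \cite{AS} exist for all time, but the first is not unique, the second may fatten, and neither keeps track of Floer theory. The new feature of Theorem \ref{main} is that uniqueness holds in the same class as existence, without any classification of singularities. We do not prove that the weak solution has finite area or that its singular times are discrete, as Joyce's conjecture also asserts. Nor do we treat $n\ge3$; the restriction enters only through Theorem \ref{split}.

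Here is the idea of the proof. The main step is to split a sheaf into a part with large Legendrian angle and a part with small angle, with no morphisms from the first to the second. When $n=2$, a rotation reduces this to a statement about the Laplacian of a multi-valued function, which we prove by examining the longest bar of a barcode. Given the splitting, a comparison principle follows by doubling only the time variable. To construct solutions, we push the part with angle above $c$ in the Reeb direction, and we cycle rapidly through the values of $c$. The comparison principle shows that these approximations form a Cauchy sequence.

Several ingredients are borrowed. The sheaf framework and its Fourier transform are due to Tamarkin \cite{Ta}, and the inequality between degrees and angles goes back to \cite{TY}. Angles of microsupports also appear in the conjectures of \cite{HKKP}. Our splitting is modeled on the tilting construction for algebraic surfaces \cite{Br}, and a single step of our scheme is a version of Deligne's d\'ecalage \cite{D}. Doubling of variables and the convergence of monotone schemes come from the theory of viscosity solutions \cite{CIL,BS}. Limits of sheaves are taken as in \cite{AI,GV}.

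\bigskip

\section{Legendrian mean curvature flow of sheaves}\label{secdef}

Give $\R^{2n+1}$ the coordinates $(x,y,z)$ and the contact form $\eta=dz-y\cdot dx$. A Legendrian projects to an exact Lagrangian in $\C^n$, with coordinate $w=x+iy$. A \textbf{Legendrian angle} is a continuous real function $\theta$ such that $dw_1\wedge\dots\wedge dw_n=\pm e^{i\theta}dvol$. The flow is
\begin{equation}\label{flow}
\eta(\p_t\Lambda_t)=\theta ,
\end{equation}
and its projection moves by the mean curvature vector $J\nabla\theta$. For a function $u$ on $\R^n$ we write
\[
\theta(u)=\sum_i\arctan\lambda_i(D^2u).
\]
This is an angle for the $1$-jet of $u$, and \eqref{flow} then reads $u_t=\theta(u)$.

\subsection{Admissible sheaves}

Fix a finite field $\kk$. A \emph{sheaf} will mean an object of the bounded derived category of sheaves of $\kk$-vector spaces, and an \emph{ordinary} sheaf is one concentrated in degree zero. We follow \cite{KS}. In particular $\MS(X)$ is the microsupport, $\cH^jX$ is a cohomology sheaf, and $X_Z$ is the restriction to $Z$ extended by zero.

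Let $W$ be a vector field with flow $\phi_r$. We call $X$ \textbf{monotone along $W$} if every covector in $\MS(X)$ is nonnegative on $W$. The microlocal cut-off lemma \cite[Propositions 3.5.4 and 5.2.3], applied in a flow box, says that this holds if and only if
\begin{equation}\label{arc}
R\Gamma_c\big(\{\phi_r(p):0\le r<r_0\};X\big)=0
\end{equation}
for every embedded half-open arc of the flow. We record three consequences.

\begin{enumerate}
\item[(a.)] Monotonicity passes to cones. It passes to cohomology sheaves, since an arc has cohomological dimension one. Hence it passes to kernels, images and cokernels of morphisms of ordinary sheaves.

\item[(b.)] An ordinary sheaf $H$ is monotone exactly when each germ at the end of a closed arc extends uniquely along the arc. For complete $W$, this gives morphisms $\phi_r^{-1}H\to H$, $r\ge0$. A subsheaf preserved by these morphisms is again monotone.

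\item[(c.)] Let $\gamma$ be a closed convex cone with nonempty interior in a vector space, and let $X$ be monotone along the constant fields in $-\gamma$. If $C$ is compact and convex with $p\in C\subset p+\gamma$, then $R\Gamma(C;X)=X_p$, because $C\setminus\{p\}$ is fibered by half-open arcs. So there are transitive \emph{transition maps} $X_p\to X_{p'}$ for $p'\in p+\gamma$. For an ordinary sheaf $H$, a germ at $p$ extends uniquely to $p+\gamma$, and every germ at $p$ comes from a point of the open cone $p-\operatorname{int}\gamma$. It follows that, on this open cone, the transition maps into $H_p$ form a morphism from $H$ to a constant sheaf.
\end{enumerate}

\begin{definition}
A sheaf $X$ on $\R^n\times\R$ is \textbf{admissible} if it has the following properties:
\begin{enumerate}
\item[(I.)] Its support is compact.
\item[(II.)] For some $R>0$, $\MS(X)\subset\{\zeta(dz-y\cdot dx):\zeta\ge0,\ |y|\le R\}$.
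\item[(III.)] For $z'<z$, the transition map $H^*(X_{(x,z)})\to H^*(X_{(x,z')})$ has finite rank.
\end{enumerate}
Its \textbf{Legendrian} is the compact set $\Lambda(X)$ of those $(x,y,z)$ for which the covector $dz-y\cdot dx$ at $(x,z)$ lies in $\MS(X)$.
\end{definition}

Property (II.) is the hypothesis of (c.) with $\gamma=\{z\le-R|x|\}$. Property (III.) is called q-tameness in persistence theory \cite{CSGO}. The basic example is $\kk_{\{f(x)\le z<g(x)\}}$, where the graphs of $f$ and $g$ meet in cusps and enclose a lens. Its Legendrian projects to a balanced figure-eight if $n=1$, and to an immersed sphere if $n=2$.

Let $X$ be a sheaf on a product $B\times\R$ that is monotone along $\p_z$, with $z$ bounded on its support. For an upper semicontinuous function $\psi$ on $B$, we set
\[
X|_\psi=R(\mathrm{pr}_B)_!\,X_{\{z\le\psi\}}.
\]
By \eqref{arc}, over a locally closed set on which $\psi$ is continuous, this is the pullback of $X$ to the graph of $\psi$. If $\psi\le\psi'$, restriction gives a morphism $X|_{\psi'}\to X|_\psi$. In particular, if $\T_c$ is translation by $c$ in the $z$-direction, there are natural morphisms
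\[
\tau_c:X\to\T_cX,\qquad c\ge0,
\]
which commute with the pullbacks and direct images used below. The \textbf{interleaving distance} between $X$ and $Y$ is the infimum of those $c$ for which there are morphisms $X\to\T_cY$ and $Y\to\T_cX$ whose two composites equal $\tau_{2c}$.

\begin{lemma}\label{finite}
Let $X$ be a sheaf on $\R^m\times\R$ satisfying \textup{(II.)} and \textup{(III.)}. Let $B$ be a bounded product of intervals, over which $X$ has bounded support, and let $\psi$ be continuous on $\R^m$. Then $H_c^*(B;X|_{\psi+\eps})\to H^*_c(B;X|_\psi)$ has finite rank for every $\eps>0$.
\end{lemma}

\begin{proof}
Consider a long exact sequence of such groups. If lowering by $\eps$ has finite rank on two terms, at all heights, then lowering by $2\eps$ has finite rank on the third. So we may assume that $X=H$ is ordinary. Subdivide $B$ into small cubes and filter by skeleta. This filtration has length at most $m+1$, however fine the subdivision is. It therefore suffices to treat one small open cell, with $\eps'=\eps/(m+1)$ in place of $\eps$.

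Pick $x_0$ in the cell. Let $p$ and $p'$ lie over $x_0$ at heights $\psi(x_0)+2\eps'/3$ and $\psi(x_0)+\eps'/3$. By (c.), over a small enough cell the morphism $H|_{\psi+\eps'}\to H|_\psi$ factors through the morphism of constant sheaves given by $H_p\to H_{p'}$. This has finite rank.
\end{proof}

The first remark in this proof also shows that admissible sheaves form a triangulated category.

\subsection{Bounds on the angle}

A polynomial $q$ of degree at most two defines the Lagrangian plane $y=Dq(x)$, which has angle $\theta(q)$. For admissible $X$ we put
\[
X(q)=R\Gamma(\R^n;X|_q)=R\Gamma(\{z\le q\};X).
\]
Cohomology is continuous along decreasing families of compact sets, so
\begin{equation}\label{cont}
H^*X(q)=\varinjlim_{\eps\downarrow0}H^*X(q+\eps),\qquad H^*(X_{(x,z)})=\varinjlim_{\eps\downarrow0}H^*(X_{(x,z+\eps)}).
\end{equation}
Thus a nonzero class in $H^jX(q)$ forces $H^jX(q')\ne0$ for an open set of $q'$ that has $q$ in its closure. For this reason it will be enough to test with a dense set of polynomials.

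\begin{definition}\label{defangle}
Let $\Sigma(X)$ be the closure of $\{\theta(q)-\pi j:H^jX(q)\neq0\}$. We write
\[
X\succeq c\ \text{ if }\ \Sigma(X)\subset[c-n\pi,\infty),\qquad
X\preceq c\ \text{ if }\ \Sigma(X)\subset(-\infty,c-\pi],
\]
and say that $X$ has \textbf{angle at least $c$}, or \textbf{at most $c$}.
\end{definition}

Both conditions are stable under extensions and under vertical translation, and the shift $[1]$ adds $\pi$ to $c$. Every admissible $X$ satisfies $a\preceq X\preceq b$ for some $a<b$. The constants in the definition are explained by formula \eqref{degree} below.

\begin{lemma}\label{stalk}
If $\cH^dX\ne0$, then $-n\pi/2-\pi d\in\Sigma(X)$.
\end{lemma}

\begin{proof}
By \eqref{cont}, some transition map $H^d(X_{(x_0,z_0+2\eps)})\to H^d(X_{(x_0,z_0)})$ is nonzero. Let $q=z_0+\eps-N|x-x_0|^2$. For large $N$, the set $\{z\le q\}$ contains $(x_0,z_0)$ and lies in $(x_0,z_0+2\eps)+\gamma$. So the transition map factors through $H^dX(q)$. Let $N\to\infty$.
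\end{proof}

\subsection{Weak solutions}

Let $F$ be a sheaf on $[0,T]\times\R^n\times\R$, with time slices $F_t$. Given an interval $I\subset[0,T]$ and a continuous function $\varphi(t)$, we pull $F$ back by $(t,x,z)\mapsto(t,x,z+\varphi(t))$ and take the direct image with compact supports along $I$. The result is a sheaf $F\st{I,\varphi}$ on $\R^n\times\R$ with stalks
\[
F\st{I,\varphi}_{(x,z)}=R\Gamma_c\big(\{(t,x,z+\varphi(t)):t\in I\};F\big).
\]
When $\varphi(t)=vt$ we write $F\st{I,v}$. A partition of $I$ into finitely many intervals presents $F\st{I,\varphi}$ as an iterated extension of the corresponding pieces.

\begin{definition}
We call $F$ a \textbf{path} if its support is compact, its slices are admissible with a common $R$, and for some $a<b$,
\[
F\st{[s,t),b}=0\quad\text{and}\quad F\st{(s,t],a}=0\qquad\text{for all }s<t.
\]
We then say that $F$ has \textbf{speeds in $[a,b]$}.
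\end{definition}

These two conditions are \eqref{arc} for the fields $\p_t+b\p_z$ and $-\p_t-a\p_z$. They remain true if we extend $F$ to all $t\in\R$ by translating its end slices at speed $a$. The extension therefore has microsupport in
\[
\{\zeta(dz-v\,dt-y\cdot dx):\zeta\ge0,\ a\le v\le b,\ |y|\le R\}.
\]
Using \eqref{arc} again, we get, for piecewise smooth $\varphi$,
\begin{equation}\label{speed}
F\st{[s,t),\varphi}=0\ \text{ if }\varphi'\ge b,\qquad F\st{(s,t],\varphi}=0\ \text{ if }\varphi'\le a.
\end{equation}
Computing $F\st{[s,t],v}$ from either end now gives distinguished triangles
\begin{equation}\label{ends}
\begin{aligned}
\T_{-vs}F_s\to\T_{-vt}F_t\to F\st{[s,t),v}[1]&\qquad(v\le a),\\
F\st{(s,t],v}\to\T_{-vt}F_t\to\T_{-vs}F_s&\qquad(v\ge b).
\end{aligned}
\end{equation}
Each $F\st{I,\varphi}$ is admissible: (II.) follows from \eqref{arc} by base change, and (III.) from Lemma~\ref{finite}. Two paths on adjacent intervals that agree at the common time can be glued, by taking the fiber of the difference of their restriction maps to that time.

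\begin{definition}\label{defweak}
A path $F$ is a \textbf{subsolution} if
\[
F\st{[s,t),v}[1]\succeq v\qquad\text{for all }s<t\text{ and }v\in\R,
\]
and it is a \textbf{supersolution} if
\[
F\st{(s,t],v}\preceq v\qquad\text{for all }s<t\text{ and }v\in\R.
\]
A path with both properties is a \textbf{weak solution} of Legendrian mean curvature flow.
\end{definition}

In view of \eqref{speed}, the first sheaf sees only the part of $F$ that moves faster than $v$, and the second sees only the part that moves more slowly. So the definition asks that fast parts have large angle and slow parts have small angle.

\bigskip

\section{Classical solutions with singularities}\label{secclassical}

We now check Definition \ref{defweak} against equation \eqref{flow}. Suppose that $\Lambda(X)$ is a smooth Legendrian near $p=(x_0,y_0,z_0)$, with an angle $\theta$. Suppose that its projection meets the plane of $q$ transversally at $(x_0,y_0)$. In a suitable unitary basis, the tangent plane is obtained from the plane of $q$ by rotating the coordinates through angles $\alpha_i\in(0,\pi)$. The \emph{degree} of the intersection is the integer $j$ defined by
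\begin{equation}\label{degree}
\theta(p)=\theta(q)-\pi j+\sum_{i=1}^n\alpha_i .
\end{equation}
We say that $X$ \textbf{has angle $\theta$} if, for all such $p$ and $q$, the microlocal stalk
\[
R\Gamma_{\{z-q(x)\ge z_0-q(x_0)\}}(X)_{(x_0,z_0)}
\]
is concentrated in degree $j+1$. This is the notion of purity in \cite[Section 7.5]{KS}, with the shift recorded by $\theta$. For example, $\kk_{\{f\le z<g\}}$ has angle $\theta(g)$ on its upper sheet and $\theta(f)+\pi$ on its lower sheet. As $q$ is lowered, a class in $H^jX(q)$ appears at an intersection of degree $j$ and disappears at one of degree $j-1$. With \eqref{degree}, this accounts for Definition \ref{defangle}.

\begin{definition}
A path $F$ is \textbf{classical almost everywhere} if there is a closed set $S\subset[0,T]\times\R^{2n+1}$ with the following properties:
\begin{enumerate}
\item[(1.)] For almost every $t$, the slice $S_t$ has zero $n$-dimensional Hausdorff measure.
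\item[(2.)] Outside $S$, and for $0<t<T$, the nonzero covectors in $\MS(F)$ are the positive multiples of $dz-\eta(\p_t\Lambda_t)\,dt-y\cdot dx$ along a smooth family of embedded Legendrians $\Lambda_t$.
\item[(3.)] This family solves \eqref{flow}, and $F_t$ has angle $\theta$ along it.
\end{enumerate}
\end{definition}

Nothing else is assumed near $S$, and $S$ may contain whole time slices.

\begin{proposition}\label{classical}
A path that is classical almost everywhere is a weak solution.
\end{proposition}

\begin{proof}
Fix a symmetric matrix $Q$, and let $q=\frac12x\cdot Qx+\beta\cdot x$. Call a time $t\in(0,T)$ \emph{good} if the set $\{y=Dq(x)\}$ misses $S_t$ and meets $\Lambda_t$ transversally, at points $p_i$ where the values $z_i$ of $z-q(x)$ are distinct. By compactness, the good times form an open set.

For almost every $\beta$, almost every time is good. Indeed, when $S_t$ is null, the first two requirements hold for almost every $\beta$, by Sard's theorem for the map $y-Qx$. Also $\p z_i/\p\beta=-x_i$, and two points with the same $x_i$ and $z_i$ coincide, so the third requirement fails only on hypersurfaces. Fubini's theorem gives the claim. By \eqref{cont}, it is enough to test with such $q$ and their vertical translates.

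Let $E$ be the direct image of $F$ under $(t,x,z)\mapsto(t,z-q(x))$. Near a good time, the estimate for proper direct images \cite[Proposition 5.4.4]{KS} shows that $E$ is locally constant off the disjoint curves $z=z_i(t)$. By \eqref{flow}, $z_i'=\theta(p_i)$. The fiber of the transition map across such a curve is the microlocal stalk at $p_i$. Removing the curves one at a time from the top, we see that $E$ is locally in time an iterated extension of sheaves
\[
V_i\otimes\kk_{\{z<z_i(t)\}}[-j_i],
\]
where $V_i$ is a vector space and $j_i$ is the degree of $p_i$.

Restrict such a sheaf to a line of slope $v$ over a short interval $[s,t)$. Half-open intervals have no compactly supported cohomology. So there is cohomology only in degree $j_i+1$, and only if the line enters $\{z<z_i\}$. In that case $\theta(p_i)=z_i'>v$ at some time, and \eqref{degree} gives
\[
\theta(q)-\pi j_i>v-n\pi .
\]
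Over $(s,t]$, there is cohomology only in degree $j_i+1$, and only if the line leaves $\{z<z_i\}$. Then $\theta(p_i)<v$ at some time, so
\[
\theta(q)-\pi(j_i+1)<v-\pi .
\]
Thus the groups that Definition \ref{defweak} requires to vanish do vanish on short intervals of good times.

A general interval $[s,t)$ is a finite disjoint union of such intervals and of others with total length less than $\eps$. Let $\varphi$ have slope $v$ on the former and slope $b$ on the latter, so that we may take $|\varphi-vt|\le C\eps$. By \eqref{speed}, the required groups vanish for $F\st{[s,t),\varphi}$. Hence they are killed by $\tau_{2C\eps}$ for $F\st{[s,t),v}$. Since $\eps$ is arbitrary, they vanish by \eqref{cont}. For $(s,t]$ we use slope $a$ in place of $b$.
\end{proof}

\bigskip

\section{Splitting a sheaf at a given angle}

Put $\tilde z=z-\frac12x\cdot y$. A subset of $\R^{2n+1}$ will be called convex if it is convex in the coordinates $(x,y,\tilde z)$. The goal of this section is the following.

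\begin{theorem}\label{split}
Let $n\le2$ and $c\in\R$.
\begin{enumerate}
\item[(i.)] If $A\succeq c$ and $B\preceq c'+\pi$ are admissible, with $c'<c$, then $\Hom(A,B)=0$.
\item[(ii.)] Every path $K$ with speeds in $[a,b]$ fits into a distinguished triangle $A\to K\to B$ of paths with speeds in $[a,b]$, such that $A_t\succeq c$ and $B_t\preceq c+\pi$ for all $t$. Moreover, any compact convex set that contains $\Lambda(K_t)$ contains $\Lambda(A_t)$ and $\Lambda(B_t)$, and $A_t=B_t=0$ when $K_t=0$.
\end{enumerate}
\end{theorem}

\subsection{Rotations}

A fractional version of the Fourier transform in \cite{Ta} lets us choose the value of $c$.

\begin{lemma}\label{rotate}
For each $\beta\in\R$ there is an exact autoequivalence $\cR$ of the category of admissible sheaves with $\Sigma(\cR X)=\Sigma(X)+\beta$. It moves $\Lambda(X)$ by a rotation $w\mapsto e^{i\alpha}w$ that fixes $\tilde z$. It acts on paths slice by slice, preserving their speeds.
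\end{lemma}

\begin{proof}
Since shifts add multiples of $\pi$, we may assume that $\beta=n(\alpha-\pi)$ with $0<\alpha<\pi$. Let
\[
\sigma(x,x')=\frac{(|x|^2+|x'|^2)\cos\alpha-2x\cdot x'}{2\sin\alpha}.
\]
Define $\cR X$ by pulling $X$ back under $(x,x',z')\mapsto(x,z'+\sigma(x,x'))$ and taking the direct image with compact supports along $x$. The estimates for microsupports \cite[Propositions 5.4.4 and 5.4.5]{KS} show that the nonzero part of $\MS(\cR X)$ is contained in the image of that of $\MS(X)$ under the map given by
\[
y=\p_x\sigma,\qquad y'=-\p_{x'}\sigma,\qquad z'=z-\sigma .
\]
This is the stated rotation, so (II.) holds. Outside a large ball, $\cR X$ is locally constant and vanishes somewhere, so (I.) holds. Lemma \ref{finite} gives (III.). The same formula applies to paths, and it commutes with $\st{I,\varphi}$, so it preserves speeds.

Define $\cR'$ in the same way with $-\sigma$. The stalk of $\cR'\cR X$ at $(x'',z'')$ is the compactly supported cohomology, over $(x,x')$, of the pullback of $X$ by
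\[
(x,x')\mapsto\big(x,\ z''+\sigma(x,x')-\sigma(x'',x')\big).
\]
For $x\ne x''$ the second entry is a nonconstant affine function of $x'$, and the integral over $x'$ vanishes by \eqref{arc}. Restriction to $x=x''$ therefore gives $\cR'\cR X\cong X[-n]$. The other composite is the same, so $\cR$ is an equivalence.

It remains to compute $\Sigma$. Pull $X$ back by $(x,r,z)\mapsto(x,z\pm r^2)$ and integrate over $r\in\R$. By \eqref{arc}, the result is $X[-1]$ for the plus sign and $X$ for the minus sign. Now let $q'$ be such that $D^2q'+\cot\alpha$ is invertible, with $k$ positive eigenvalues. Let $q(x)$ be the critical value of $x'\mapsto q'(x')+\sigma(x,x')$. Completing the square and integrating one variable at a time, we find
\[
(\cR X)(q')\cong X(q)[-k].
\]
If the eigenvalues of $D^2q'$ are $\tan\omega_i$, with $|\omega_i|<\pi/2$, then those of $D^2q$ are $\tan(\omega_i-\alpha)$. Exactly $n-k$ of the numbers $\omega_i-\alpha$ are less than $-\pi/2$. So $\theta(q)=\theta(q')-n\alpha+(n-k)\pi$, that is,
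\[
\theta(q')-\pi(j+k)=\theta(q)-\pi j+n(\alpha-\pi).
\]
Both $q$ and $q'$ range over dense sets, and the lemma follows.
\end{proof}

\subsection{A maximum principle for ordinary sheaves}

For $\kk_{\{f\le z<g\}}$, the next proposition says only that $g-f$ cannot be strictly subharmonic. In general there may be infinitely many sheets, branched in an arbitrary way.

\begin{proposition}\label{maxprinciple}
Let $n=2$ and $0<\delta<\pi/2$. Let $H$ be an ordinary admissible sheaf such that
\[
H^0H(q)=0\ \text{ if }\theta(q)>-\delta,\qquad H^2H(q)=0\ \text{ if }\theta(q)<\delta .
\]
Then $H=0$.
\end{proposition}

\begin{proof}
Suppose that $H\ne0$.

\medskip

Step 1. \ We isolate the longest bars. Let $L$ be the supremum of $z-z'$ over all nonzero transition maps $H_{(x,z)}\to H_{(x,z')}$. By (I.) and \eqref{cont}, $0<L<\infty$. A subsequence of a maximizing sequence converges to some $(x_0,z_+,z_-)$ with $z_+-z_-=L$. For small $\eps>0$, set
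\[
p_\eps=(x_0,z_+-\eps),\qquad p'_\eps=(x_0,z_-+\eps).
\]
The maps in the sequence eventually factor through $H_{p_\eps}\to H_{p'_\eps}$, so this map is nonzero. Its rank is finite and does not increase as $\eps\downarrow0$. Fix $\eps$ so small that the rank has reached its limit $m\ge1$. Write $p=p_\eps$ and $p'=p'_\eps$, and let $V\subset H_{p'}$ be the image. For $\eps'<\eps$, the map $H_{p_{\eps'}}\to V$ is onto and the map $V\to H_{p'_{\eps'}}$ is injective.

A nonzero $v\in V$ extends to a section over $p'+\gamma$. Let $f_v(x)$ be the lowest height over $x$ at which this section is nonzero. A nonzero $\lambda\in V^*$ defines a morphism from $H$ to the constant sheaf $\kk$ over $p-\operatorname{int}\gamma$. Let $g_\lambda(x)$ be the supremum of the heights over $x$ at which this morphism is nonzero. By the choice of $\eps$,
\begin{equation}\label{atx0}
f_v(x_0)\le z_-,\qquad g_\lambda(x_0)\ge z_+ .
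\end{equation}
By transitivity of the transition maps, these finitely many functions are defined and $R$-Lipschitz on a small disc $D$ about $x_0$, with graphs in the interiors of the two cones. Within the cones, the section is nonzero exactly on $\{z\ge f_v\}$, and the morphism is nonzero exactly on $\{z<g_\lambda\}$.

\medskip

Step 2. \ Let $u$ be one of the functions $g_\lambda$ or $-f_v$. We claim that $\theta(q)\ge\delta$ for every quadratic $q$ that touches $u$ from above in $D$.

First suppose that $q$ touches $f_v$ from below and $\theta(q)>-\delta$. After a small perturbation the touching is strict. Then the restriction of $v$ to the graph of $q$ has an isolated point in its support. Extending by zero from a neighborhood of this point gives a nonzero element of $H^0H(q)$, which is a contradiction.

Next suppose that $q$ touches $g_\lambda$ from above and $\theta(q)<\delta$. Make the touching strict, and lower $q$ slightly. In a small disc about the touching point, $O=\{q<g_\lambda\}$ is nonempty and relatively compact. So $\lambda$ defines a surjection $H|_q\to\kk_O$ of sheaves on $\R^2$. The functor $H^2_c$ is right exact on $\R^2$, and $H^2_c(O)\ne0$. Hence $H^2H(q)\ne0$, again a contradiction.

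In two variables, $\theta(q)\ge\delta$ implies $D^2q\ge-\cot\delta$ and $\Delta q\ge2\tan(\delta/2)\ge\delta$. The first inequality, holding for all upper test functions, says that $u+\frac12|x|^2\cot\delta$ is convex. By Alexandrov's theorem, $u$ is twice differentiable almost everywhere, and the second inequality gives $\Delta u\ge\delta$ at those points.

\medskip

Step 3. \ We pass to determinants. Define
\[
G(x)=\min\sum_{i=1}^mg_{\lambda_i}(x),\qquad G'(x)=\min\sum_{i=1}^m\big(-f_{v_i}(x)\big),
\]
where the minima are over the bases of $V^*$ and of $V$. We claim that both functions are strictly subharmonic.

We have $g_{\lambda+\mu}\le\max(g_\lambda,g_\mu)$, and $g_\lambda$ is unchanged when $\lambda$ is rescaled. So for each $x$, the sets $\{\lambda:g_\lambda(x)\le r\}\cup\{0\}$ form a flag in $V^*$. Any basis adapted to this flag attains the minimum $G(x)$. Any two flags have a common adapted basis. Hence, for any two points of $D$, a single sum $\sum g_{\lambda_i}\ge G$ agrees with $G$ at both. It follows that $G+\frac m2|x|^2\cot\delta$ is convex.

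There are finitely many bases. So almost every $x$ is a density point of a set on which $G$ equals one fixed sum, and almost everywhere on that set the two functions have the same Hessian. Thus $\Delta G\ge m\delta$ almost everywhere. The singular part of the Laplacian of a convex function is nonnegative, so $\Delta G\ge m\delta$ as a distribution. The functions $-f_v$ define flags in $V$ in the same way, and the same proof applies to $G'$.

\medskip

Step 4. \ Fix $x\in D$. The images $V_z$ of the maps $H_{(x,z)}\to V$ form a flag. Take a basis $v_i$ adapted to it, with dual basis $\lambda_i$. If $z$ is slightly less than $g_{\lambda_i}(x)$, then $\lambda_i$ is nonzero on $V_z$, so $v_i\in V_z$. Since $v_i$ is nonzero at the height $f_{v_i}(x)$, the definition of $L$ gives $z-f_{v_i}(x)\le L$. Summing over $i$, we obtain
\[
G(x)+G'(x)\le mL .
\]
By \eqref{atx0}, equality holds at $x_0$. A strictly subharmonic function has no interior maximum, so this contradicts Step 3.
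\end{proof}

\subsection{Construction of the splitting}

\begin{proof}[Proof of Theorem \ref{split}]
First let $n=1$. For (i.), Lemma \ref{rotate} lets us assume $c'<-\pi/2<c$. By Lemma \ref{stalk}, $A$ lies in degrees $\le0$ and $B$ in degrees $\ge1$, so $\Hom(A,B)=0$. For (ii.), we may assume $c=-\pi/2$ and take the usual truncations of $K$ in degrees $\le0$ and $\ge1$. The angle bounds are immediate, and the other claims follow from (a.). From now on $n=2$.

\medskip

Step 1. \ For (i.), we may assume that $c=\delta$ and $c'=-\delta$, with $0<\delta<\pi/2$. Then
\[
\Sigma(A)\subset[\delta-2\pi,\infty),\qquad\Sigma(B)\subset(-\infty,-\delta].
\]
By Lemma \ref{stalk}, $A$ lies in degrees $\le0$ and $B$ in degrees $\ge0$. So a morphism $A\to B$ is the same as a morphism $\cH^0A\to\cH^0B$. Its image $H$ is admissible. The group $H^0H(q)$ injects into $H^0B(q)$, which vanishes for $\theta(q)>-\delta$. The group $H^2H(q)$ is a quotient of $H^2A(q)$, which vanishes for $\theta(q)<\delta$. Proposition \ref{maxprinciple} gives $H=0$.

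\medskip

Step 2. \ For (ii.), we may assume that $c=0$. Note that $\theta(q)$ and $\Delta q$ have the same sign. Given an ordinary admissible sheaf $H$, we build a subsheaf $H^\flat$ by transfinite induction, starting from zero. If the current quotient of $H$ has a nonzero section over a set $U_q=\{z<q\}$ with $\Delta q>0$, we enlarge the subsheaf by the image of the corresponding morphism from $\kk_{U_q}$. At limit ordinals we take unions. When the process stops, $H/H^\flat$ has no such section. By induction, every morphism $H_1\to H_2$ carries $H_1^\flat$ into $H_2^\flat$. In particular, $H^\flat$ does not depend on the choices made.

Consider the vector fields
\[
W=(\xi+\mu x)\cdot\p_x+(\nu+\xi'\cdot x+2\mu z)\,\p_z ,
\]
with $\xi,\xi'\in\R^2$ and $\mu,\nu\in\R$. Their flows permute the sets $U_q$ and preserve the Hessian of $q$, so they commute with $\flat$. By (b.), if $H$ is monotone along $W$, then so are $H^\flat$ and $H/H^\flat$. Now
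\[
\eta(W)=\nu+\xi'\cdot x-\xi\cdot y+2\mu\tilde z
\]
is an arbitrary affine function of $(x,y,\tilde z)$. Thus $H^\flat$ and $H/H^\flat$ are admissible, and their Legendrians lie in every compact convex set that contains $\Lambda(H)$.

We claim that
\begin{equation}\label{torsion}
H^0(H/H^\flat)(q)=0\ \text{ if }\Delta q>0,\qquad H^2H^\flat(q')=0\ \text{ if }\Delta q'<0 .
\end{equation}
The first statement follows from the construction and \eqref{cont}. For the second, let $D$ be a closed disc such that $H$ is supported in $D\times\R$. Each successive quotient in the construction is a quotient of some $\kk_{U_q\cap(D\times\R)}$ with $\Delta q>0$. On the graph of $q'$, this is the constant sheaf on $\{x\in D:q'<q\}$. Since $q-q'$ is strictly subharmonic, every component of this set meets $\p D$. So each component is a surface with nonempty boundary, and its $H^2_c$ vanishes. Finally, $H^2_c$ is right exact and commutes with increasing unions. This proves \eqref{torsion}.

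\medskip

Step 3. \ Now let $H=\cH^0K$, a sheaf on spacetime. Its transition maps along $\p_t+b\p_z$ and $-\p_t-a\p_z$ are morphisms between vertical translates of the slices $H_t$. They therefore preserve the family of subsheaves $H_t^\flat$.

A germ of $H_t^\flat$ at $(x,z)$ comes from one at $(x,z+\eps)$. By (c.), the latter extends to a section of $H$ near $(t,x,z)$. Each nearby germ of this section is obtained by one of the transition maps above, followed by a transition map within a slice. So it lies in the corresponding $H^\flat_{t'}$. Thus the $H_t^\flat$ are the slices of a subsheaf $H^\flat\subset H$. By (b.), it is a path with speeds in $[a,b]$.

Let $K^{\le0}$ be the truncation of $K$ in degrees $\le0$. Let $A$ be the fiber of $K^{\le0}\to H/H^\flat$, and let $B$ be the cone of $A\to K$. Then $A$ lies in degrees $\le0$ with $\cH^0A=H^\flat$, and $B$ lies in degrees $\ge0$ with $\cH^0B=H/H^\flat$. Recall that $|\theta(q)|<\pi$. The condition $A_t\succeq0$ asks that $H^jA_t(q)=0$ when $\theta(q)-\pi j<-2\pi$, and the only case to check is $j=2$, $\Delta q<0$. The condition $B_t\preceq\pi$ asks that $H^jB_t(q)=0$ when $\theta(q)-\pi j>0$, and the only case to check is $j=0$, $\Delta q>0$. Both are given by \eqref{torsion}. The remaining claims hold for each cohomology sheaf of $A$ and $B$, by (a.) and Step 2.
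\end{proof}

\bigskip

\section{Comparison principle}

From here on $n\le2$. We need a comparison principle that allows small errors. We say that $X\succeq c$ \emph{up to $e$} if $\tau_e:X\to\T_eX$ factors through an admissible sheaf with angle at least $c$, and similarly for $X\preceq c$. Reading Definition \ref{defweak} up to $e$ defines \textbf{$e$-subsolutions}, \textbf{$e$-supersolutions} and \textbf{$e$-solutions}.

For a path $G$, let $G^\circ=G_{\{t>0\}}$. There is an exact sequence
\begin{equation}\label{restrict}
\Hom(F,G^\circ)\to\Hom(F,G)\to\Hom(F_0,G_0)\to\Hom(F,G^\circ[1]).
\end{equation}

\begin{proposition}\label{compare}
Given $a<b$, $T>0$ and $\rho>0$, there is an $e>0$ with the following property. Let $F$ be an $e$-subsolution and $G$ an $e$-supersolution on $[0,T]$, both with speeds in $[a,b]$. Then the map
\[
\tau_\rho:\Hom(F,G^\circ[k])\to\Hom(F,\T_\rho G^\circ[k])
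\]
is zero for all $k\le1$.
\end{proposition}

\begin{proof}
Let $\Psi(t,s)$ be a bounded lower semicontinuous function on $(0,T]\times[0,T]$. Regard $G$ as a sheaf in the variables $(s,x,z')$. Pull it back to the closed set $\{z'\le z-\Psi(t,s)\}$, take the direct image with compact supports along $(s,z')$, and extend by zero to $t=0$. We obtain a sheaf $G^\Psi$ in the variables $(t,x,z)$. It is the analogue of an inf-convolution in time. If $\Psi\le\Psi'$, there is a morphism $G^\Psi\to G^{\Psi'}$, and when $\Psi'=\Psi+c$ this morphism is $\tau_c$.

\medskip

Step 1. \ Fix $\eps>0$, and put
\[
\psi(r)=\frac{r^2}{2\eps}+br,\qquad\Psi(t,s)=\psi(t-s)+\eps t .
\]
Let $\psi_1$ be the continuous function with $\psi_1=\psi$ for $r\ge0$ and $\psi_1'=\min(a,\psi')$ for $r<0$. Set $\Psi_1(t,s)=\psi_1(t-s)$. The function $s\mapsto-\Psi_1(t,s)$ has slope at least $b$ on $[0,t)$ and at most $a$ on $(t,T]$. By \eqref{speed}, these two intervals contribute nothing, so restriction to $s=t$ gives
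\[
G^{\Psi_1}\cong G^\circ .
\]
We also have $|\Psi-\Psi_1|\le\eps\big(T+\frac12(b-a)^2\big)$.

\medskip

Step 2. \ We replace $\Psi$ by a piecewise affine function. Let $h=T/m$, and divide the domain into the cells
\[
C_{ij}=(ih,(i+1)h]\times J_j,\qquad 0\le i<m,\quad0\le j\le m,
\]
where $J_0=\{0\}$ and $J_j=((j-1)h,jh]$ for $j\ge1$. Let $\ell_{ij}$ be the affine function tangent to $\Psi$ at $(ih,jh)$, and let $\kappa=2h^2/\eps$. On the closure of $C_{ij}$ we have $\Psi-\kappa\le\ell_{ij}\le\Psi$. Define
\[
\Psi_2=\ell_{ij}+(i+j)\kappa\quad\text{on }C_{ij}.
\]
If $C_{ij}$ meets the closure of another cell $C_{i'j'}$, then $i'+j'>i+j$. Therefore $\Psi_2$ is lower semicontinuous. Since $|\Psi_2-\Psi|\le2m\kappa=4Th/\eps$, we can fix $m$ so large that
\[
|\Psi_2-\Psi_1|\le C\eps,\qquad C=1+T+\tfrac12(b-a)^2 .
\]
Consequently $\tau_{2C\eps}:G^\circ\to\T_{2C\eps}G^\circ$ factors through $\T_{C\eps}G^{\Psi_2}$.

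\medskip

Step 3. \ Adding the cells in order of increasing $i+j$ presents $G^{\Psi_2}$, or any vertical translate of it, as an iterated extension of $m(m+1)$ sheaves $P_{ij}$. On $C_{ij}$ we have $\Psi_2=vt-v's+\text{const}$, where
\[
v=\psi'((i-j)h)+\eps,\qquad v'=v-\eps .
\]
So $P_{ij}$ is a vertical translate $B$ of $G\st{J_j,v'}$, moving rigidly at speed $v$ during the time interval $(ih,(i+1)h]$, and extended by zero.

On the real line, $R\mathcal{H}om(\kk_{[t_0,t_1)},\kk_\R)=\kk_{(t_0,t_1]}$. Hence Verdier duality for the projection along $t$ gives
\[
\Hom(F,P_{ij}[k])=\Hom\big(A,B[k]\big),\qquad A=F\st{[ih,(i+1)h),v}[1].
\]
If $j=0$, then $v\ge b$, and $A=0$ by \eqref{speed}. If $j\ge1$ and $k\le1$, then up to $e$ we have $A\succeq v$ and $B[k]\preceq v'+\pi$. Since $v'<v$, Theorem \ref{split}(i.) shows that every morphism $A\to B[k]$ vanishes after composition with $\tau_e$ on both sides. So $\tau_{2e}$ kills $\Hom(F,P_{ij}[k])$.

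By the long exact sequences, $\tau_{2em(m+1)}$ kills $\Hom(F,\T_{C\eps}G^{\Psi_2}[k])$. To finish, choose $\eps$ with $2C\eps\le\rho/2$, then $m$ as in Step 2, and then $e$ with $2em(m+1)\le\rho/2$.
\end{proof}

\begin{corollary}\label{exact}
If $F$ is a subsolution and $G$ is a supersolution, then $\Hom(F,G^\circ[k])=0$ for $k\le1$. In particular, $\Hom(F,G)\to\Hom(F_0,G_0)$ is bijective.
\end{corollary}

\begin{proof}
By \eqref{cont}, $F$ is the homotopy colimit of the sheaves $\T_{-1/l}F$. By Proposition \ref{compare}, for $k\le1$ the maps in the inverse system $\Hom(\T_{-1/l}F,G^\circ[k])$ are zero. So its $\varprojlim$ and $\varprojlim^1$ vanish, and Milnor's exact sequence gives the first claim. The second follows from \eqref{restrict}.
\end{proof}

\bigskip

\section{Existence of the flow}

We begin with a motion that has only two speeds. Heuristically, sheets with angle above $c$ move at speed $b$, and sheets with angle below $c$ move at speed $a$.

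\begin{lemma}\label{step}
Let $a<b$, $a\preceq X\preceq b$, $c\in[a,b]$ and $h>0$. There is a path $Y$ on $[0,h]$, with speeds in $[a,b]$ and $Y_0=X$, such that $a\preceq Y_t\preceq b$ for all $t$ and
\[
Y\st{[0,h),a}[1]\succeq c,\qquad Y\st{(0,h],b}\preceq c .
\]
Any compact convex set that contains $\Lambda(\T_{at}X)$ and $\Lambda(\T_{bt}X)$ contains $\Lambda(Y_t)$.
\end{lemma}

\begin{proof}
Let $X^a$ and $X^b$ be the paths with slices $\T_{at}X$ and $\T_{bt}X$. Let $K$ be the fiber of the natural morphism $X^a\to X^b$, so that $K_0=0$. Theorem \ref{split}(ii.) gives a triangle $A\to K\to B$ with $A_t\succeq c-\pi$, $B_t\preceq c$ and $A_0=B_0=0$. Let $Y$ be the cone of $A\to X^a$. By the octahedral axiom there are triangles
\[
X^a\to Y\to A[1],\qquad B\to Y\to X^b .
\]
They give the claims about $Y_0$, the speeds, the angles and $\Lambda(Y_t)$.

Since $X^a\st{[0,h),a}=0$, the first triangle and \eqref{ends} identify $Y\st{[0,h),a}[1]$ with $\T_{-ah}A_h[1]\succeq c$. Since $X^b\st{(0,h],b}=0$, the second triangle identifies $Y\st{(0,h],b}$ with $\T_{-bh}B_h\preceq c$.
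\end{proof}

Fix $X$ and $a<b$ with $a\preceq X\preceq b$. For a positive integer $N$, let
\[
c_i=a+\frac iN(b-a),\qquad1\le i\le N .
\]
Divide $[0,T]$ into $N^2$ equal steps. Starting from $X$, apply Lemma \ref{step} on each step, letting $c$ run $N$ times through the list $c_1,\dots,c_N$. Gluing gives a path $Y^N$ with speeds in $[a,b]$.

Let $\Omega$ be the convex hull of the projection of $\Lambda(X)$ to $\C^n$. By Lemma \ref{step}, the Legendrians of all the $Y^N_t$ project into $\Omega$, and $\tilde z$ is uniformly bounded on them. Thus the paths $Y^N$ have a common $R$ and are supported in a common compact set. By Lemma \ref{stalk}, they also lie in a common range of degrees.

\begin{proposition}\label{consistent}
For every $e>0$, the path $Y^N$ is an $e$-solution when $N$ is large.
\end{proposition}

\begin{proof}
For $v\notin[a,b]$, both inequalities hold exactly, by \eqref{speed}, \eqref{ends} and the bounds $a\preceq Y^N_t\preceq b$.

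Let $v\in[a,b]$ and $s<t$. On the complete steps inside $[s,t]$, let $\varphi$ have slope $b$ when $c_i\le v$ and slope $a$ when $c_i>v$. The mean slope over a full cycle is within $(b-a)/N$ of $v$. So whichever of the slopes $a$, $b$ we use on the incomplete steps at the two ends, we can take $\varphi$ to be within $C/N$ of the linear function of slope $v$. Here $C$ depends only on $(b-a)T$.

First use slope $b$ at the ends. By \eqref{speed}, only the complete steps with $c_i>v$ contribute to $Y^N\st{[s,t),\varphi}[1]$. By Lemma \ref{step}, each of them contributes a sheaf with angle at least $c_i$. Hence
\[
Y^N\st{[s,t),\varphi}[1]\succeq v .
\]
Next use slope $a$ at the ends. Only the complete steps with $c_i\le v$ contribute to $Y^N\st{(s,t],\varphi}$, and so
\[
Y^N\st{(s,t],\varphi}\preceq v .
\]
In both cases, the morphism $\tau_{2C/N}$ of $Y^N\st{I,v}$ factors through a vertical translate of $Y^N\st{I,\varphi}$.
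\end{proof}

We can now assemble the main result.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\rho_k=2^{-k}$. Choose $e_k\downarrow0$ so that Proposition \ref{compare} holds with $\rho=\rho_k$ and $e=e_k$. By Proposition \ref{consistent}, we can choose an $e_k$-solution $Z^k$ among the paths $Y^N$. For $l\ge k$, Proposition \ref{compare} and \eqref{restrict} provide morphisms
\[
Z^k\to\T_{\rho_k}Z^l,\qquad Z^l\to\T_{\rho_k}Z^k
\]
that restrict to $\tau_{\rho_k}$ at $t=0$. Each composite agrees with $\tau_{2\rho_k}$ at $t=0$. By the same proposition, it becomes $\tau_{3\rho_k}$ after composition with $\tau_{\rho_k}$. Define $F$ as the homotopy colimit of the resulting sequence
\[
\cdots\to\T_{-2\rho_k}Z^k\to\T_{-2\rho_{k+1}}Z^{k+1}\to\cdots .
\]

Pullbacks and compactly supported cohomology commute with this colimit. Thus $F_0\cong X$ by \eqref{cont}, and $F$ inherits the common bounds on degrees and supports. By \eqref{arc}, it also inherits (II.), the bounds on speeds, and the property that the Legendrians project into $\Omega$. For $l\ge k$, the morphism $\tau_{4\rho_k}$ of $Z^l$ factors through a translate of the morphism $\tau_{\rho_k}$ of $Z^k$. So the rank of any fixed transition map of $Z^l$ between distinct heights is bounded independently of $l$. This gives (III.), and $F$ is a path.

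Consider a group that Definition \ref{defweak} requires to vanish for $F$. It is the direct limit of the corresponding groups for $\T_{-2\rho_k}Z^k$, which are killed by $\tau_{e_k}$. So it is killed by $\tau_\eps$ for every $\eps>0$. This holds for all vertical translates of the test polynomial, so the group is zero by \eqref{cont}. We have shown that $F$ is a weak solution satisfying (iii.).

By Corollary \ref{exact}, a morphism between the initial data of two weak solutions has exactly one extension. Applying this to the identity of $X$ in both directions gives uniqueness. Vertical translates of weak solutions are weak solutions, so an interleaving of the initial data also extends. Its composites equal $\tau_{2c}$, because they do so at $t=0$. Since we may start at any time, (i.) follows. Finally, (ii.) follows from uniqueness and Proposition~\ref{classical}.
\end{proof}

Proposition \ref{compare}, applied to $F$ and $Y^N$, also shows that the whole sequence $Y^N$ converges to $F$ in the interleaving distance.

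\begin{proof}[Proof of Corollary \ref{maincor}]
Over a compact time interval on which the flow is smooth and embedded, it extends to a compactly supported contact isotopy. By \cite{GKS}, this isotopy carries the given sheaf along, producing a sheaf $F$ on spacetime whose microsupport is as in (2.), with $S$ empty. Its slices have microlocal rank one. Hence $F_t(q)$ has finite-dimensional cohomology for generic $q$, and (III.) follows from the factorization in the proof of Lemma \ref{stalk}. After a shift in degree, $F_t$ has angle $\theta$ by \cite[Section 7.5]{KS}. So $F$ is a classical path, and Theorem \ref{main} applies.
\end{proof}

\bigskip

\section{Estimates for the extinction time}\label{secext}

Each lobe of a balanced figure-eight loses area at a rate between $\pi$ and $2\pi$; see \cite{G,DHW}. The resulting bounds on the lifespan extend to all weak solutions. The lobe area is replaced by the following two numbers:
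\begin{align*}
E(X)&=\inf\{c\ge0:\ \tau_c:X\to\T_cX\text{ is zero}\},\\
L(X)&=\sup\{c\ge0:\ H^*X(q)\to H^*X(q-c)\text{ is nonzero for some }q\}.
\end{align*}
Here $X\neq0$. We have $0<L(X)\le E(X)<\infty$, by \eqref{cont} and because $X$ and $\T_cX$ have disjoint supports for large $c$.

\begin{theorem}
The weak solution starting from $X\ne0$ vanishes after a finite time $t_{max}$, and
\[
\frac{L(X)}{(n+1)\pi}\le t_{max}\le\frac{E(X)}{\pi}.
\]
\end{theorem}

\begin{proof}
By uniqueness, a solution that vanishes at one time vanishes at all later times.

For the upper bound, let $c>E(X)$ and $T=c/\pi$. Let $G$ be the path with slices $G_t=\T_{c-\pi t}F_t$. Then $G\st{(s,t],v}$ is a translate of $F\st{(s,t],v+\pi}$, so $G[-1]$ is a supersolution. Corollary \ref{exact} gives $\Hom(F,G^\circ)=0$. The natural morphism $F\to G$ is zero at $t=0$, so it is zero by \eqref{restrict}. At $t=T$ it is the identity of $F_T$. Therefore $F_T=0$.

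For the lower bound, suppose that $F_t=0$. Take a class in $H^jX(q)$, and choose
\[
v_0<\theta(q)-\pi j,\qquad v_1>\theta(q)-\pi j+(n+1)\pi .
\]
Since $F$ is a supersolution, $H^{j+1}F\st{(0,t],v_0}(q)=0$. So the class extends to the group $H^jF\st{[0,t],v_0}(q)$. Over $[0,t]$, the line of slope $v_1$ with the same final point lies below the line of slope $v_0$. We may therefore restrict the extended class to
\[
H^jF\st{[0,t],v_1}(q-c),\qquad c=(v_1-v_0)t .
\]
Since $F_t=0$, this group equals $H^jF\st{[0,t),v_1}(q-c)$, which vanishes because $F$ is a subsolution. Restricting to time zero, we find that the original class dies in $H^jX(q-c)$. Letting $v_1-v_0$ decrease to $(n+1)\pi$ gives $L(X)\le(n+1)\pi t$.
\end{proof}

\end{document}
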